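\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand{\re}{\mathbb{R}}
\newcommand{\cpx}{\mathbb{C}}
\newcommand{\bL}{\underline{L}}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\tc}{\operatorname{tc}}
\newcommand{\Po}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\PH}{\mathrm{PH}}
\newcommand{\PAR}{\mathrm{PAR}}
\newcommand{\FPAR}{\mathrm{FPAR}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Discriminants and the Real Polynomial Hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S\subseteq\re^n$ be defined by a first order formula with $k$ blocks of quantifiers. We bound the arithmetic complexity of its boundary $\partial S$. When $k$ is fixed, we show that an irreducible polynomial vanishing on an $(n-1)$-dimensional piece of $\partial S$ has border complexity polynomial in its degree and in the size of the formula. When $S$ is defined by the homotopy type of the fibers of a semialgebraic family, we prove a similar bound. Both proofs place $\partial S$ on a limit of discriminantal hypersurfaces. Combined with the border lower bounds for the permanent announced in November 2026, these results separate the polynomial hierarchy from parallel polynomial time in the Blum--Shub--Smale model: $\PH_\re\ne\PAR_\re$ and $\PH_\cpx\ne\PAR_\cpx$. They also show that counting connected components is not $\FPAR_\re$-hard, which answers a question of B\"urgisser and Cucker.
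\end{abstract}

\section{Introduction}

Let $S$ be a semialgebraic set given as
\begin{equation}\label{eq:S}
S=\{x\in\re^n:\ Q_1y^{(1)}\cdots Q_ky^{(k)}\ \psi(x,y^{(1)},\ldots,y^{(k)})\},
\end{equation}
where the $Q_i$ are alternating quantifiers, each $y^{(i)}$ is a block of real variables, and $\psi$ is quantifier free. Which hypersurfaces can bound $S$ when the formula is short? Can a few quantifiers describe the graph of a polynomial that is hard to evaluate? These are the questions of this paper.

They are tied to a basic problem about computation over the reals. In the model of Blum, Shub and Smale \cite{BCSS} there are inclusions
\[
\Po_\re\subseteq\NP_\re\subseteq\PH_\re\subseteq\PAR_\re\subseteq\mathrm{EXP}_\re .
\]
The polynomial hierarchy $\PH_\re$ corresponds to descriptions \eqref{eq:S} with $k$ fixed. The class $\PAR_\re$ of parallel polynomial time is the real counterpart of PSPACE. Cucker \cite{Cuc} showed in 1992 that the last inclusion is strict. To our knowledge, it has remained open whether $\PH_\re$, or even $\NP_\re$, differs from $\PAR_\re$. A related question was asked by B\"urgisser and Cucker \cite[Sec.~10, Problem~2]{BC2}. The number of connected components of a semialgebraic set is computable in the function class $\FPAR_\re$, and they asked whether it is hard for that class. In the additive model, the Betti numbers of semilinear sets are complete for the corresponding class \cite{BC1}.

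When $k=0$, the boundary is well understood. An irreducible equation $f$ of a piece of $\partial S$ divides one of the polynomials in $\psi$. Extending work of Kaltofen \cite{Kal}, B\"urgisser \cite{Bur04} proved that a low degree factor of an easy polynomial has small border complexity. So checking the value of the permanent is as hard as approximating it by circuits. When $k\ge1$, this argument breaks down. Quantifier elimination produces resultants and discriminants of exponential degree, and no small circuits are known for any nonzero multiple of them (see \cite{Bur26}).

Recently, superpolynomial lower bounds on the border complexity of the permanent were announced in two preprints \cite{Claude,OAI}. With \cite{Bur04} they give $\Po_\re\ne\PAR_\re$, the strongest separation of this kind that we know of. Prunescu \cite{Pru} has used them to bound the cost of evaluating the Knapsack polynomial. Some circuit lower bound is unavoidable here, since Koiran and Perifel \cite{KP} showed that $\Po_\re\ne\PAR_\re$ already implies one for uniform circuits.

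Our approach comes from convex algebraic geometry. Nie \cite{Nie} studied cones of nonnegative polynomials, which are defined by one universal block. He used the Fritz John conditions to place their boundaries on discriminants. He then used irreducibility to carry information from a real piece of the boundary to a whole complex hypersurface, and so excluded polynomial barriers and linear matrix inequalities. We extend the first step to any number of blocks, and apply the second step to the cost of Taylor expansions.

\bigskip\noindent
{\bf Contributions}\quad
Although a discriminant may be hard to evaluate, its local branches always have cheap Taylor polynomials. This is proved in Section~\ref{sec:disc}. Suppose \eqref{eq:S} has $N$ variables and each polynomial in $\psi$ is computable with $s$ operations. In Section~\ref{sec:quant} we show that every irreducible $f$ of degree $d$ vanishing on an $(n-1)$-dimensional piece of $\partial S$ has border complexity
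\[
O\big(d^7(s+N)(N+2)^{2k+2}\big).
\]
No smoothness or compactness is assumed, and the number of polynomials in $\psi$ is unrestricted. Section~\ref{sec:top} treats the locus where the homotopy type of a semialgebraic set changes. These three sections do not use \cite{Claude,OAI}.

In Section~\ref{sec:lower} we combine these results with the permanent bound of either preprint. We obtain $\PH_\re\ne\PAR_\re$ and $\PH_\cpx\ne\PAR_\cpx$. We show that no homotopy invariant is $\FPAR_\re$-hard, which settles the question of B\"urgisser and Cucker. We also show that the hyperbolicity cone of the matching polynomial has no semidefinite or copositive lift of polynomial size. Section~\ref{sec:pre} collects the results that we quote.

\section{Some preliminaries}\label{sec:pre}

\subsection{Notations}

The Euclidean boundary of $S$ is $\partial S$, and the complex zero set of $f$ is $V(f)$. If $h=h_jt^j+h_{j+1}t^{j+1}+\cdots$ with $h_j\ne0$, then $\tc_th=h_j$ is the \emph{trailing coefficient} of $h$ in $t$. It is multiplicative in $h$. The sign $\simeq$ means homotopy equivalence. A statement holds for $0<\theta_1\ll\cdots\ll\theta_r\ll1$ if it holds when $\theta_r,\ldots,\theta_1$ are chosen in this order, each positive and small enough in terms of the earlier choices. The constants in $O(\cdot)$ are absolute, except in exponents.

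\subsection{Circuits and the permanent}

For a polynomial $f$, let $L(f)$ be the least number of operations $+,-,\times$ that compute $f$ from its variables and complex constants. The \emph{border complexity} $\bL(f)$ is the least $r$ such that $f$ is a coefficientwise limit of polynomials with $L\le r$. By a theorem of Alder, this agrees with the definition by circuits over $\cpx(\epsilon)$. We refer to \cite[Secs.~2, 3]{Bur04} for this and the following facts.
\begin{itemize}
\item[(C1)] The polynomials of degree at most $d$ with $\bL\le r$ form a Zariski closed set.
\item[(C2)] Extracting the terms of degree $d$, or of degree at most $d$, multiplies $L$ and $\bL$ by at most $O(d^2)$.
\end{itemize}
We also need a more generous count. A tuple of polynomials has \emph{cost} $\sigma$ if it is computed by at most $\sigma$ operations, where a power $u\mapsto u^M$ with any integer $M\ge1$ counts as one operation. By the chain rule, a partial derivative then has cost $O(\sigma)$.

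Let $\per_q$ be the permanent of a $q\times q$ matrix of variables.

\begin{theorem}[{\cite[Thm.~1.4]{Claude}, \cite[Thm.~1.1]{OAI}}]\label{thm:per}
There is $c>0$ such that
\[
\bL(\per_q)\ge\exp(c\,\ell(q))\quad\text{for all large }q.
\]
Here $\ell(q)=(\log q)^{4/3}$ by \cite{Claude}, and $\ell(q)=(\log q/\log\log q)^2$ by \cite{OAI}.
\end{theorem}

Both sources are preprints. We quote them as stated in \cite[Sec.~5]{Pru}, which reports that the first bound is covered by a Lean formalization. Theorem~\ref{thm:per} is used only in Section~\ref{sec:lower}. The separations there need only that $\bL(\per_q)$ is not polynomially bounded.

\subsection{Formulas and machines}

A set $S$ has \emph{format} $(k,N,s)$ if it can be written as in \eqref{eq:S} with at most $N$ variables in total, where $\psi$ is any finite Boolean combination of sign conditions on real polynomials $p$ with $L(p)\le s$. Empty blocks are allowed.

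A language over $\re$ is in $\PH_\re$ if it is defined by a fixed number of quantifier blocks of polynomial length, followed by a test that a real machine performs in polynomial time. It is in $\PAR_\re$ if it is decided by uniform algebraic circuits of polynomial depth. The classes over $\cpx$ are defined in the same way \cite{BCSS}.

On inputs of fixed length, a machine that runs for $\tau$ steps unrolls into a finite tree. Along each path, every register holds a quotient $a/b$ of polynomials, where $b\ne0$ at the inputs following that path. All these polynomials are computed with $O(\tau)$ operations, and $a/b$ has the sign of $ab$. Hence, for $A\in\PH_\re$, the sets $A\cap\re^n$ have format $(k,n^{O(1)},n^{O(1)})$ with $k$ fixed.

\subsection{Generalized gradients}

Let $g:\re^a\to\re$ be locally Lipschitz. Its Clarke gradient $Dg(w)$ is the convex hull of all limits of $\nabla g(w_j)$, where $w_j\to w$ through points of differentiability. Any null set may be avoided in this definition. The following facts are standard \cite[Chap.~2]{Cla}.
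\begin{itemize}
\item[(G1)] The sets $Dg(w)$ are nonempty and locally bounded, and $Dg$ has closed graph. For a polynomial $p$, we have $D(p-g)=\nabla p-Dg$.
\item[(G2)] The function $g^\circ(w;e)=\limsup_{w'\to w,\,\tau\downarrow0}(g(w'+\tau e)-g(w'))/\tau$ is sublinear in $e$. We have $\xi\in Dg(w)$ if and only if $\xi^Te\le g^\circ(w;e)$ for all $e$.
\item[(G3)] If $g$ is built from finitely many polynomials $p$ by $\max$ and $\min$, then $Dg(w)$ lies in the convex hull of those $\nabla p(w)$ for which $p(w)=g(w)$.
\end{itemize}
We also use the deformation lemma for Lipschitz functions (see \cite{Cha}).
\begin{itemize}
\item[(G4)] If $g^{-1}([v,v'])$ is compact and $0\notin Dg$ on it, then $\{g\le v\}$ is a deformation retract of $\{g\le v'\}$.
\end{itemize}
Indeed, a partition of unity gives a smooth vector field $X$ near $g^{-1}([v,v'])$ with $\xi^TX(w)\le-1$ for all $\xi\in Dg(w)$. Along its flow $g$ decreases at rate at least one, and one follows the flow down to the level $v$.

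\section{Branches of discriminants}\label{sec:disc}

In this section all variables are complex, and one of them, called $z$, is distinguished. Let $h(w,z)$ be a nonzero polynomial with $w\in\cpx^a$. A \emph{branch} of $h$ is a holomorphic function $\varphi$ on an open ball such that $h(w,\varphi(w))=0$. Let $J^d_p\varphi$ be the Taylor polynomial of degree $d$ of $\xi\mapsto\varphi(p+\xi)$. For $d\ge1$ define
\[
\kappa_d(h)=\max\big\{\bL(J^d_p\varphi):\ \varphi\text{ is a branch of }h\text{ defined at }p\big\},
\]
with $\kappa_d(h)=0$ if $h$ does not involve $z$. A branch of a product is a branch of a factor, so
\begin{equation}\label{eq:prod}
\kappa_d(h_1h_2)=\max\{\kappa_d(h_1),\kappa_d(h_2)\}.
\end{equation}
Thus we may multiply any number of polynomials without loss. For an irreducible polynomial, a single branch controls all the others.

\begin{lem}\label{lem:irr}
Let $h$ be irreducible. If some branch $\varphi$ satisfies $\bL(J_p^d\varphi)\le r$ at every point $p$ of its domain, then $\kappa_d(h)\le r$.
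\end{lem}
\begin{proof}
The polynomials $h$ and $\partial h/\partial z$ are coprime, so their ideal contains a nonzero polynomial $R(w)$. The variety $U=\{h=0,\ \partial h/\partial z\ne0\}$ is irreducible of dimension $a$. Exactly one germ of a branch passes through each point of $U$. By implicit differentiation, its Taylor coefficients are regular functions on $U$. By (C1), the points where its Taylor polynomial has $\bL\le r$ form a Zariski closed subset of $U$. This subset contains the graph of $\varphi$ over $\{R\ne0\}$, which has dimension $a$, so it equals $U$. The bound therefore holds for every branch at all $p$ with $R(p)\ne0$. It extends to the remaining points by continuity and (C1).
\end{proof}

The next lemma replaces a multiple solution by nearby simple ones. A zero of a map $\cpx^m\to\cpx^m$ is \emph{simple} if the Jacobian is invertible there.

\begin{lem}\label{lem:simple}
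Let $G(w,t,y)$ be a polynomial map $\cpx^a\times\cpx\times\cpx^m\to\cpx^m$. Suppose that
\begin{itemize}
\item near one of its points, the zero set of $G(w,0,y)$ is the graph of a holomorphic map $y_0(w)$, and
\item for some nonzero polynomial $R(w,t)$, all zeros of $G(w,t,\cdot)$ are simple whenever $R(w,t)\ne0$.
\end{itemize}
Then there are an open ball $W$ and, for all small $t\ne0$, holomorphic maps $y_t:W\to\cpx^m$ such that $y_t(w)$ is a simple zero of $G(w,t,\cdot)$ and $y_t\to y_0$ uniformly as $t\to0$.
\end{lem}
\begin{proof}
Choose an open ball $W_0\subset\cpx^a$ and a closed ball $B\subset\cpx^m$ such that, for $w\in W_0$, the only zero of $G(w,0,\cdot)$ in $B$ is the interior point $y_0(w)$. Choose a ball $W$ whose closure lies in $W_0$ and contains no zero of $\tc_tR$. Then $R(w,t)\ne0$ for all $w\in W$ and all small $t\ne0$.

By compactness, the zeros of $G(w,t,\cdot)$ in $B$ tend to $y_0(w)$ as $t\to0$, uniformly in $w\in W$. In particular they avoid $\partial B$. At least one zero exists, because an isolated zero of a holomorphic map has positive topological degree. Since the zeros are simple, they form a finite covering of $W$. Take $y_t$ to be a section of it.
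\end{proof}

\begin{lem}\label{lem:tc}
For every nonzero polynomial $h(w,t,z)$, we have $\kappa_d(\tc_th)\le\kappa_d(h)$.
\end{lem}
\begin{proof}
By \eqref{eq:prod}, we may assume that $h$ is irreducible and involves $z$. Then $\tc_th=h(w,0,z)$. Let $f$ be an irreducible factor of $\tc_th$ that involves $z$. Near a general point of $V(f)$, the zero set of $\tc_th$ is the graph of a branch $\varphi_0$ of $f$. Apply Lemma~\ref{lem:simple} to $G=h$, with a nonzero $R(w,t)$ from the ideal of $h$ and $\partial h/\partial z$. We get simple roots $\varphi_t(w)$ that converge uniformly to $\varphi_0(w)$ on a ball.

By the implicit function theorem, $\varphi_t$ is locally obtained from a branch of $h$ by fixing the variable $t$. So $\bL(J_p^d\varphi_t)\le\kappa_d(h)$. The Taylor coefficients converge, and (C1) gives the same bound for $\varphi_0$. Lemma~\ref{lem:irr} now gives $\kappa_d(f)\le\kappa_d(h)$.
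\end{proof}

We now come to discriminants. Recall that $v$ is a critical value of a polynomial $\Lag(u)$ if $\Lag(u)=v$ and $\nabla\Lag(u)=0$ for some $u$. The combination of perturbation and Newton iteration used below is due, for one equation, to B\"urgisser and Lickteig (see \cite{Bur04}). Perturbing degenerate systems is a classical device in elimination \cite{Can}.

\begin{theorem}\label{thm:disc}
Let $\Lag(w,z,u)$ be a polynomial of cost $\sigma$, where $w\in\cpx^a$ and $u\in\cpx^m$. There is a nonzero polynomial $\Delta_\Lag(w,v,z)$ with the following properties.
\begin{itemize}
\item[(i)] It vanishes whenever $v$ is a critical value of $\Lag(w,z,\cdot)$.
\item[(ii)] For all $d\ge1$, we have $\kappa_d(\Delta_\Lag)=O\big(d^4(m+1)(\sigma+m+a+1)\big)$.
\end{itemize}
\end{theorem}
\begin{proof}
Write $\bar w=(w,v)\in\cpx^{a+1}$ and $y=(z,u)\in\cpx^{m+1}$. Consider the variety defined by
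\begin{equation}\label{eq:crit}
\Lag(w,z,u)=v,\qquad\nabla_u\Lag(w,z,u)=0.
\end{equation}
A polynomial has finitely many critical values. So the image of this variety in the $(\bar w,z)$-space has dimension at most $a+1$. By \eqref{eq:prod}, it suffices to find, for each irreducible component $Z$, a nonzero $h(\bar w,z)$ that vanishes on $Z$ and satisfies the bound in (ii).

If $Z$ does not dominate the $\bar w$-space, take a polynomial in $\bar w$ alone. Otherwise the closure of the image of $Z$ in the $(\bar w,z)$-space is an irreducible hypersurface. Let $h$ be its irreducible equation.

First we pass to a square system with an isolated solution. Write $\dim Z=a+1+e$, where $e\le m$. Choose a smooth point of $Z$ that lies on no other component and at which the projection to $\bar w$ is a submersion. Add to \eqref{eq:crit} $e$ affine equations in $y$ that cut the fiber transversally at this point. Near the point, the zero set of the resulting system $F$ is the graph $Y\subseteq Z$ of a holomorphic map $y_0(\bar w)$.

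Let $G$ consist of $m+1$ general linear combinations of the equations in $F$. For the chosen value of $\bar w$, the map $G(\bar w,\cdot)$ has only finitely many zeros outside $V(F)$, since each general combination lowers the dimension of that part. So our point is isolated in its fiber of $V(G)$, and $V(G)$ has dimension $a+1$ there. Its singular locus has smaller dimension. Hence $Y$ contains a nearby smooth point of $V(G)$, and around that point $V(G)=Y$.

Next we perturb. The critical values of the polynomial map $(\bar w,y)\mapsto(\bar w,G(\bar w,y))$ lie on a hypersurface $R_1(\bar w,b)=0$. Fix $b$ with $R_1(\cdot,b)\not\equiv0$. Lemma~\ref{lem:simple} applies to $G-tb$ with $R=R_1(\bar w,tb)$. It gives simple solutions $y_t\to y_0$ on a ball $W$.

Finally, fix a small $t\ne0$ and $p\in W$. Let $A$ be the Jacobian of $G$ in $y$ at $(p,y_t(p))$, which is a constant invertible matrix. Define vectors of polynomials in $\xi$ by
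\[
y^{[0]}=y_t(p),\qquad y^{[j+1]}=y^{[j]}-A^{-1}\big(G(p+\xi,y^{[j]})-tb\big).
\]
Each step multiplies the error $y^{[j]}-y_t(p+\xi)$ by a matrix of power series without constant terms. So $y^{[d]}$ agrees with $y_t(p+\xi)$ up to degree $d$. The map $G$ has cost $O((m+1)(\sigma+m+1))$, and hence $y^{[d]}$ has cost $O(d(m+1)(\sigma+m+a+1))$.

Replace each power operation by its Taylor polynomial of degree $d$ at the constant term of its argument. This takes $O(d)$ ordinary operations and changes no term of degree at most $d$. By (C2), the Taylor polynomial of the first coordinate of $y_t$ satisfies the bound in (ii). By (C1), so does that of the first coordinate of $y_0$, at every $p\in W$. This coordinate is a branch of $h$, and Lemma~\ref{lem:irr} completes the proof.
\end{proof}

\section{Sets defined by quantifiers}\label{sec:quant}

This section treats the boundary of a set $S\subseteq\re^n$ of format $(k,N,s)$. From now on the distinguished variable is $z=x_n$. We first describe $S$ by a Lipschitz function built from $k$ nested maxima. Then we show that every value of this function is a critical value of a polynomial of small cost.

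\subsection{Replacing quantifiers by maxima}

We say that $g:\re^a\times\re\to\re$ \emph{represents} a set $A\subseteq\re^a$ if $g(w,t)$ is semialgebraic, locally Lipschitz, nondecreasing in $t$, and
\[
A=\{w:\ g(w,t)\le0\text{ for some }t\in(0,1]\}.
\]
The parameter $t$ allows sets that are neither open nor closed. The next lemma rests on an inequality of \L ojasiewicz type. Schaefer and \v Stefankovi\v c \cite{SS} use related estimates to restrict quantifiers to bounded domains.

\begin{lem}\label{lem:rep}
Suppose $g(w,y,t)$ represents $A\subseteq\re^a\times\re^b$. Then, for some integer $M\ge1$, the set
$A'=\{w:\ (w,y)\notin A\text{ for all }y\in[0,1]^b\}$ is represented by
\begin{equation}\label{eq:step}
g'(w,c)=\max_{(y,t)\in[0,1]^{b+1}}\big(c\,t^M-g(w,y,t)\big).
\end{equation}
\end{lem}
\begin{proof}
The function $g'$ is semialgebraic, locally Lipschitz and nondecreasing in $c$. Put $\gamma(w,t)=\min_{y\in[0,1]^b}g(w,y,t)$. Then $w\in A'$ if and only if $\gamma(w,\cdot)>0$ on $(0,1]$. Also, $g'(w,c)\le0$ if and only if $\gamma(w,t)\ge ct^M$ on $[0,1]$. For $c>0$ the second condition implies the first.

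For the converse, let $M$ exceed the sum of the degrees of the polynomials in a quantifier free description of the graph of $\gamma$. Fix $w\in A'$. Specialize these polynomials at $w$ and multiply those that remain nonzero. The product $P(t,v)$ vanishes on the graph of $\gamma(w,\cdot)$, because this graph has no interior point. After dividing by a power of $v$, we have $P(t,0)\not\equiv0$, and still $P(t,\gamma(w,t))=0$ for $t\in(0,1]$. So there are $c_1,c_2>0$ such that, for small $t>0$,
\[
c_1t^M\le|P(t,0)|=|P(t,0)-P(t,\gamma(w,t))|\le c_2\,\gamma(w,t).
\]
Since $\gamma(w,\cdot)$ is continuous on $[0,1]$ and positive on $(0,1]$, some $c\in(0,1]$ satisfies $\gamma(w,t)\ge ct^M$ on all of $[0,1]$.
\end{proof}

\subsection{Lagrangians for nested maxima}

Let $g:\re^a\to\re$ be locally Lipschitz. A real polynomial $\Lag(w,u)$ \emph{certifies} a vector $\xi$ at $w$ if there is a real $u$ with
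\begin{equation}\label{eq:cert}
\Lag(w,u)=g(w),\qquad\nabla_w\Lag(w,u)=\xi,\qquad\nabla_u\Lag(w,u)=0.
\end{equation}
We say $g$ has \emph{type} $(m,\sigma)$ if there is a finite family of polynomials, each of cost $\sigma$ and with at most $m$ auxiliary variables $u$, such that every $\xi\in Dg(w)$ at every $w$ is certified by one of them.

Certificates can be averaged. If $\Lag_0,\ldots,\Lag_a$ certify $\xi_0,\ldots,\xi_a$ at the same point $w$, then
\begin{equation}\label{eq:cayley}
(1-\lambda_1-\cdots-\lambda_a)\,\Lag_0(w,u_0)+\sum_{j=1}^a\lambda_j\,\Lag_j(w,u_j)
\end{equation}
certifies every convex combination of the $\xi_j$. Its auxiliary variables are the $\lambda_j$ and the disjoint blocks $u_j$. The derivative in $\lambda_j$ vanishes because all the $\Lag_j$ take the value $g(w)$. This is a form of the Cayley trick for discriminants of several polynomials (see \cite{GKZ} and \cite[Sec.~3]{Nie}). By Carath\'eodory's theorem, $a+1$ terms suffice for any point of a convex hull in $\re^a$.

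\begin{lem}\label{lem:type}
\begin{itemize}
\item[(i)] A function on $\re^a$ built by $\max$ and $\min$ from finitely many real polynomials of cost $\sigma$ has type $\big(a,\,(a+1)(\sigma+O(1))\big)$.
\item[(ii)] If $g(w,y)$ on $\re^a\times\re^b$ has type $(m,\sigma)$, then $\gamma(w)=\max_{y\in[0,1]^b}g(w,y)$ has type
\[
\big((a+1)(m+3b+1),\ (a+1)(\sigma+O(b+1))\big).
\]
\end{itemize}
\end{lem}
\begin{proof}
(i) A polynomial that agrees with the function at $w$ certifies its own gradient there, with no auxiliary variable. Apply (G3) and \eqref{eq:cayley}.

(ii) Let $\xi$ be a limit of gradients of $\gamma$ at points tending to $w$. We claim that there are $y\in[0,1]^b$ and $\eta\in\re^b$ with
\begin{equation}\label{eq:kkt}
g(w,y)=\gamma(w),\qquad(\xi,\eta)\in Dg(w,y),\qquad\eta_iy_i(1-y_i)=0\quad\text{for all }i.
\end{equation}
By (G1) and compactness, this property passes to limits. So we may assume that $\gamma$ is differentiable at $w$ and $\xi=\nabla\gamma(w)$.

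Let $y$ be a maximizer. Let $E$ be the space of directions $(e,e')\in\re^a\times\re^b$ with $e'_i=0$ whenever $y_i\in\{0,1\}$. For $(e,e')\in E$ and small $\tau>0$,
\[
g(w-\tau e,y-\tau e')\le\gamma(w-\tau e)=g(w,y)-\tau\,\xi^Te+o(\tau).
\]
Hence $\xi^Te\le g^\circ((w,y);(e,e'))$ on $E$. By the Hahn--Banach theorem and (G2), the functional $(e,e')\mapsto\xi^Te$ on $E$ extends to an element $(\xi,\eta)$ of $Dg(w,y)$. It has $\eta_i=0$ when $0<y_i<1$. This proves the claim.

Let $\Lag(w,y,u)$ certify $(\xi,\eta)$ for $g$ at $(w,y)$. Consider
\[
\Lag'=\Lag(w,y,u)+\sum_{i=1}^b\mu_i\big(y_i(1-y_i)-r_i^2\big),
\]
with auxiliary variables $(y,u,\mu,r)$. Set $r_i=\sqrt{y_i(1-y_i)}$ and $\mu_i=(2y_i-1)\eta_i$. By \eqref{eq:kkt},
\[
\frac{\partial\Lag'}{\partial y_i}=4\eta_iy_i(1-y_i)=0,\qquad
\frac{\partial\Lag'}{\partial r_i}=-2\mu_ir_i=0,\qquad
\frac{\partial\Lag'}{\partial\mu_i}=0.
\]
So $\Lag'$ certifies $\xi$ for $\gamma$ at $w$. There are finitely many polynomials $\Lag'$, and $D\gamma(w)$ is the convex hull of the limits $\xi$. The result follows from \eqref{eq:cayley}.
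\end{proof}

\begin{exm}
Averaging is needed even in simple cases. We have
\[
\min_{y\in\re}\max\{x_1+y,\ x_2-y\}=(x_1+x_2)/2 .
\]
Neither $x_1+y$ nor $x_2-y$ has a critical point in $y$. But $(1-\lambda)(x_1+y)+\lambda(x_2-y)$ is critical at $\lambda=1/2$, $y=(x_2-x_1)/2$, and its value there is $(x_1+x_2)/2$.
\qed
\end{exm}

\subsection{The boundary}

Now we put the pieces together.

\begin{theorem}\label{thm:main}
Let $S\subseteq\re^n$ have format $(k,N,s)$, and put $\Theta=(s+N)(N+2)^{2k+2}$.
\begin{itemize}
\item[(i)] The boundary $\partial S$ lies in the zero set of a nonzero polynomial $h\in\cpx[x]$ with $\kappa_d(h)=O(d^4\Theta)$ for all $d\ge1$.
\item[(ii)] If $f\in\cpx[x]$ is irreducible of degree $d$ and $\partial S\cap V(f)$ has dimension $n-1$, then $\bL(f)=O(d^7\Theta)$.
\end{itemize}
\end{theorem}
\begin{proof}
(i) We first make the quantified variables range over $[0,1]$. Let $\chi(y)=(2y-1)/(y(1-y))$ for $0<y<1$, and $\chi(y)=0$ otherwise. Then $\chi$ maps $[0,1]$ onto $\re$. Substitute $\chi(y_i)$ for every quantified variable $y_i$. Split into cases according to which $y_i$ lie in $(0,1)$, and clear the positive denominators gate by gate. This gives a quantifier free formula in the same variables, whose polynomials have $L=O(s+N)$.

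A set and its complement have the same boundary. So we may assume that $S$ is defined by
\[
\neg\exists y^{(1)}\ \neg\exists y^{(2)}\cdots\neg\exists y^{(k)}\ \psi',
\]
with all blocks ranging over unit cubes. Write $\psi'$ as a disjunction of conjunctions of conditions $p\ge0$ and $p>0$. Replace these conditions by $-p$ and $t-p$ respectively, conjunction by $\max$, and disjunction by $\min$. The resulting function $g_0$ represents the set defined by $\psi'$. Applying Lemma~\ref{lem:rep} $k$ times gives $g_1,\ldots,g_k$, where $g=g_k$ represents $S$.

Put $\nu=N+2\ge3$. Each $g_j$ has at most $\nu-1$ arguments. If $g_{j-1}$ has type $(m,\sigma)$, then $ct^M-g_{j-1}$ has type $(m,\sigma+3)$ by (G1). So Lemma~\ref{lem:type} shows that $g_j$ has type $(m_j,\sigma_j)$, where
\[
m_0\le\nu,\quad\sigma_0=O(\nu(s+N)),\quad
m_j\le\nu(m_{j-1}+3\nu),\quad\sigma_j\le\nu(\sigma_{j-1}+O(\nu)).
\]
Summing geometric series gives $m_k=O(\nu^{k+1})$ and $\sigma_k=O(\nu^{k+1}(s+N))$.

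Let $H(x,t,v)$ be the product of the polynomials $\Delta_\Lag$ over the finite family for $g$. Since $Dg(x,t)$ is never empty, \eqref{eq:cert} shows that $g(x,t)$ is always a critical value of some $\Lag(x,t,\cdot)$. By Theorem~\ref{thm:disc} and \eqref{eq:prod},
\begin{equation}\label{eq:H}
H(x,t,g(x,t))=0\ \text{ for all real }(x,t),\qquad\kappa_d(H)=O(d^4\Theta).
\end{equation}
Put $h=\tc_t\tc_vH$. Lemma~\ref{lem:tc} gives $\kappa_d(h)=O(d^4\Theta)$.

It remains to show that $h$ vanishes on $\partial S$. Let $B\subset\re^n$ be a closed ball on which $h$ has no zero. Write $H=v^jH_1$ with $H_1(x,t,0)=\tc_vH$. There is $t_0\in(0,1]$ such that $H_1(x,t,0)\ne0$ on $B\times(0,t_0]$.

Fix $t\in(0,t_0]$, and suppose $g(x,t)=0$ for some $x\in B$. Then $H_1(x',t,g(x',t))\ne0$ for $x'$ near $x$, so \eqref{eq:H} forces $j>0$ and $g(x',t)=0$. Thus the zero set of $g(\cdot,t)$ is open and closed in $B$, and the sign of $g(\cdot,t)$ is constant on $B$. By monotonicity, $x\in S$ if and only if $g(x,t)\le0$ for some $t\in(0,t_0]$. Hence $B$ lies in $S$ or misses $S$, and its center is not in $\partial S$.

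(ii) After a real substitution $x_i\mapsto x_i+\alpha_ix_n$ $(i<n)$ and a scaling, we may assume that $z^d$ has coefficient one in $f$. This changes $s$ and $\bL(f)$ by $O(n)$. The Zariski closure of $\partial S\cap V(f)$ has dimension $n-1$, so it equals the irreducible hypersurface $V(f)$. Therefore $f$ divides $h$, and $\kappa_d(f)=O(d^4\Theta)$.

Near a general $p\in\cpx^{n-1}$, the polynomial $f$ has $d$ distinct branches $\varphi_i$, and
\[
f(p+\xi,z)=\prod_{i=1}^d\big(z-\varphi_i(p+\xi)\big).
\]
The left side has degree $d$. So it is the part of degree at most $d$ of $\prod_i(z-J_p^d\varphi_i)$. By (C2), $\bL(f)=O(d^3(\kappa_d(f)+1)+n)=O(d^7\Theta)$.
\end{proof}

\section{Sets defined by homotopy type}\label{sec:top}

Let $T\subseteq\re^n\times\re^m$ be semialgebraic, with fibers $T_x=\{y:(x,y)\in T\}$. Conditions such as ``$T_x$ is connected'' are not known to have short descriptions with boundedly many blocks, so they need a separate argument. As in the work of Basu and Vorobjov \cite{BV}, we look at the critical values of a perturbed family.

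We use three standard facts of semialgebraic topology \cite{BPR}. The fibers $T_x$ have finitely many homeomorphism types. A semialgebraic set is homotopy equivalent to its intersection with any sufficiently large open ball centered at the origin. If $G$ is continuous and semialgebraic with compact sublevel sets, then $\{G\le v\}\simeq\{G\le0\}$ for small $v>0$.

We also need compact approximations. A \emph{sign set} of a finite list of polynomials is obtained by imposing one of $p>0$, $p<0$, $p=0$ on each member $p$. If $K$ is a union of sign sets, let $K_{\delta,\epsilon}$ be obtained by replacing these conditions by $p\ge\delta$, $p\le-\delta$, $|p|\le\epsilon$ respectively.

\begin{theorem}[{Gabrielov and Vorobjov \cite[Thm.~1.10]{GV}}]\label{thm:GV}
Let $K\subset\re^m$ be a bounded union of sign sets, and let $r>m$. For $0<\epsilon_0\ll\delta_0\ll\cdots\ll\epsilon_r\ll\delta_r\ll1$, we have
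$K\simeq K_{\delta_0,\epsilon_0}\cup\cdots\cup K_{\delta_r,\epsilon_r}$.
\end{theorem}

\begin{theorem}\label{thm:top}
Let $T\subseteq\re^n\times\re^m$ have format $(0,N,s)$. There is a nonzero $h\in\cpx[x]$ with the following properties.
\begin{itemize}
\item[(i)] For all $d\ge1$, we have $\kappa_d(h)=O(d^4N^2(s+N))$.
\item[(ii)] If $h$ has no zero on a closed ball $B\subset\re^n$, then all fibers $T_x$ with $x\in B$ are homotopy equivalent.
\end{itemize}
\end{theorem}
\begin{proof}
(i) Write $T$ as a union of sign sets, and add the condition $1-\rho\|y\|^2>0$ to each of them. Take $r=m+1$ and $\theta=(\epsilon_0,\delta_0,\ldots,\epsilon_r,\delta_r,\rho)$. For the truncated fiber, the union in Theorem~\ref{thm:GV} has the form $\{y:G(x,\theta,y)\le0\}$. Here $G$ is a minimum of maxima of polynomials $\delta_j\pm p$ and $\pm p-\epsilon_j$, each of cost $O(s+N)$. A sign set that is empty for a given $x$ contributes nothing when $\epsilon_j\ll\delta_j$, by compactness. For positive $\theta$ we have
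\begin{equation}\label{eq:proper}
G(x,\theta,y)\ge\rho\|y\|^2-1.
\end{equation}

Suppose the Clarke gradient of $G(x,\theta,\cdot)$ contains $0$ at $y$, and let $v=G(x,\theta,y)$. By (G3), there are $m+1$ of the polynomials in $G$, say $p_0,\ldots,p_m$, that equal $v$ at this point and whose gradients in $y$ have $0$ in their convex hull. So $v$ is a critical value of
\[
\Lag=(1-\lambda_1-\cdots-\lambda_m)\,p_0+\lambda_1p_1+\cdots+\lambda_mp_m
\]
as a function of $(y,\lambda)$. Let $H(x,\theta,v)$ be the product of the $\Delta_\Lag$ over all choices of $p_0,\ldots,p_m$. Let $h(x)$ be obtained from $H$ by taking trailing coefficients in $v,\epsilon_0,\delta_0,\ldots,\epsilon_r,\delta_r,\rho$, in this order. The bound follows from Theorem~\ref{thm:disc}, \eqref{eq:prod} and Lemma~\ref{lem:tc}.

(ii) If $\tc_tP$ has no zero on a compact set, then neither does $P(\cdot,t)$ for small $t>0$. Applying this repeatedly, we see that $H(\cdot,\theta,v)$ has no zero on $B$ for
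\[
0<v\ll\epsilon_0\ll\delta_0\ll\cdots\ll\epsilon_r\ll\delta_r\ll\rho\ll1.
\]
Let $x',x''\in B$, and write $K(x,v)=\{y:G(x,\theta,y)\le v\}$. By the above and Theorem~\ref{thm:GV}, we can fix $\theta$ and $v_0>0$ such that
\begin{itemize}
\item $K(x',v_0)\simeq T_{x'}$ and $K(x'',v_0)\simeq T_{x''}$, and
\item $H(x,\theta,v)\ne0$ for all $x\in B$ and $0<v\le v_0$.
\end{itemize}
By (G4), the inclusion $K(x,v)\subseteq K(x,v')$ is then a homotopy equivalence for all $x\in B$ and $0<v\le v'\le v_0$.

By \eqref{eq:proper}, all these sets lie in one compact ball. So uniform continuity of $G$ gives, for $\tilde x\in B$ near $x$,
\[
K(x,v_0/4)\subseteq K(\tilde x,v_0/2)\subseteq K(x,3v_0/4)\subseteq K(\tilde x,v_0).
\]
Any two consecutive inclusions compose to a homotopy equivalence. The middle one thus has a left and a right homotopy inverse, and is a homotopy equivalence. Therefore the homotopy type of $K(x,v_0)$ is locally constant on $B$. Since $B$ is connected, $T_{x'}\simeq T_{x''}$.
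\end{proof}

\section{Lower bounds from the permanent}\label{sec:lower}

This section applies the preceding results to the graph
\[
\Gamma_q=\{(X,z)\in\re^{q\times q}\times\re:\ z=\per_q(X)\}.
\]
The language $\Gamma=\bigcup_q\Gamma_q$ lies in $\PAR_\re$, because a uniform circuit of depth $O(q\log q)$ adds up the $q!$ terms. Note that $\partial\Gamma_q=\Gamma_q$. If a nonzero polynomial $h$ vanishes on $\Gamma_q$, then $\per_q$ is a branch of $h$. Since $J_0^q\per_q=\per_q$, we get
\begin{equation}\label{eq:per}
\bL(\per_q)\le\kappa_q(h).
\end{equation}

\subsection{The polynomial hierarchy and parallel time}

\begin{theorem}\label{thm:sep}
If $\Gamma_q$ has format $(k,N,s)$, then
\[
\bL(\per_q)=O\big(q^4(s+N)(N+2)^{2k+2}\big).
\]
Consequently, Theorem~\ref{thm:per} gives the following.
\begin{itemize}
\item[(i)] For an absolute $c>0$ and all large $q$, we have $s+N\ge\exp\big(c\,\ell(q)/(k+1)\big)$.
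\item[(ii)] The language $\Gamma$ is not in $\PH_\re$. Hence $\PH_\re\ne\PAR_\re$, and in particular $\NP_\re\ne\PAR_\re$.
\item[(iii)] $\PH_\cpx\ne\PAR_\cpx$.
\end{itemize}
\end{theorem}
\begin{proof}
The first assertion follows from Theorem~\ref{thm:main}(i) and \eqref{eq:per}. Since $N>q^2$, the logarithm of its right side is $O((k+1)\log(s+N))$. This gives (i).

If $\Gamma\in\PH_\re$, then $\Gamma_q$ has format $(k,q^{O(1)},q^{O(1)})$ with $k$ fixed. This contradicts (i), because $\ell(q)/\log q\to\infty$. So (ii) holds.

The complex graph of the permanent is in $\PAR_\cpx$. Suppose it were in $\PH_\cpx$. Splitting all numbers into real and imaginary parts, and restricting to real inputs, we would get $\Gamma\in\PH_\re$. This proves (iii).
\end{proof}

The proof allows a different formula, with arbitrary real constants, for every $q$. So $\Gamma$ also lies outside the nonuniform polynomial hierarchy. The restriction on $k$ cannot be dropped.

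\begin{exm}
Ryser's formula says that $\per_q(X)=\sum_{e\in\{0,1\}^q}p(X,e)$, where
\[
p(X,e)=\prod_{j=1}^q(2e_j-1)\prod_{i=1}^q\sum_{j=1}^qX_{ij}e_j .
\]
Use the usual halving game, starting from $z_0=z$. In round $j$ the existential player writes $z_{j-1}=a_j+b_j$, and the universal player picks $(e_j,z_j)\in\{(0,a_j),(1,b_j)\}$. The existential player can force $z_q=p(X,e)$ exactly when $z=\per_q(X)$. So $\Gamma_q$ has format $(2q,O(q^2),O(q^2))$. By Theorem~\ref{thm:sep}(i), every description of polynomial size needs $\Omega(\ell(q)/\log q)$ blocks.
\qed
\end{exm}

\subsection{Connected components and Betti numbers}

A \emph{homotopy oracle} receives a semialgebraic set and returns a finite list of numbers that depends only on its homotopy type. The set is given as usual by a quantifier free formula or a decision circuit, encoded as a bit string together with a list of real constants. Examples are the number of connected components, the Betti numbers and the Euler characteristic. Such oracles are powerful: Basu and Zell \cite{BZ} reduced a compact version of $\PH_\re$ to Betti numbers.

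\begin{theorem}\label{thm:oracle}
Fix a homotopy oracle and a language $A\in\PH_\re$. If a real machine with access to both decides $\Gamma_q$ in $\tau$ steps, then
\[
\bL(\per_q)\le(\tau+q)^{O(1)} .
\]
Consequently, by Theorem~\ref{thm:per}, no homotopy invariant of semialgebraic sets is $\FPAR_\re$-hard under polynomial time Turing reductions. In particular, this holds for the number of connected components.
\end{theorem}
\begin{proof}
We may assume that the machine tests the bits of each query before asking it. Unroll the computation on inputs $x=(X,z)$ into a tree that branches on tests and on oracle answers. At a given node, the earlier answers are fixed constants. So the registers hold quotients of polynomials in $x$ with $L=O(\tau)$.

Substitute these quotients into the test or query at the node, and clear denominators. A sign test or a query to $A$ then asks whether $x$ lies in a set of format $(k,N,s)$. A query to the homotopy oracle concerns the fiber $T_x$ of a set of format $(0,N,s)$. In both cases $N,s\le(\tau+q)^{O(1)}$, and $k$ depends only on $A$. The fibers have finitely many homotopy types, so the tree is finite.

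Let $h$ be the product, over all nodes, of the polynomials from Theorems~\ref{thm:main}(i) and~\ref{thm:top}. By \eqref{eq:prod}, $\kappa_q(h)\le(\tau+q)^{O(1)}$. If $h(x)\ne0$, then all inputs near $x$ follow the same path, so $x\notin\partial\Gamma_q$. Thus $h$ vanishes on $\Gamma_q$, and \eqref{eq:per} gives the bound.

The characteristic function of $\Gamma$ lies in $\FPAR_\re$. By the bound and Theorem~\ref{thm:per}, it has no polynomial time reduction to a homotopy oracle.
\end{proof}

\subsection{Lifts of the matching cone}

We end with a convex cone. For $w\in\re^{q\times q}$, consider the form
\[
F(t,w)=\sum_M(-1)^{|M|}\,t^{2q-2|M|}\prod_{e\in M}w_e^2 ,
\]
where $M$ runs over all matchings of the complete bipartite graph $K_{q,q}$. Its roots in $t$ are real \cite{HL}. Let $\lambda_{\max}(w)$ be the largest one. The hyperbolicity cone of $F$ is
\[
\Lambda_q=\{(t,w):\ t\ge\lambda_{\max}(w)\}.
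\]
It is a linear section of the cone of the multivariate matching polynomial. Amini \cite{Ami} showed that the latter cone is defined by a linear matrix inequality. Oliveira \cite{Oli} showed that such an inequality has superpolynomial size if the permanent is hard. His result does not allow auxiliary variables, whereas Theorem~\ref{thm:main} does.

\begin{cor}\label{cor:lift}
Let $\mathcal K$ be the cone of positive semidefinite, copositive, or completely positive $r\times r$ matrices. Suppose
\[
\Lambda_q=\{(t,w):\ A(t,w,y)\in\mathcal K\text{ for some }y\}
\]
for an affine map $A$ into symmetric matrices. Then $\bL(\per_q)\le(q+r)^{O(1)}$. By Theorem~\ref{thm:per}, it follows that $r\ge\exp(c\,\ell(q))$ for some $c>0$ and all large $q$.
\end{cor}
\begin{proof}
We may assume that $y$ has at most $r^2$ entries. In the first two cases, membership in $\mathcal K$ is expressed by one universal block. In the third, it means $A=CC^T$ for a nonnegative $r\times r^2$ matrix $C$. So the set
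\[
S=\{u\in\re^{q\times q}:\ \exists w\ \ (1,w)\in\Lambda_q\text{ and }w_e^2=u_e\text{ for all }e\}
\]
has format $(2,N,s)$ with $N,s\le(q+r)^{O(1)}$. Put $f(u)=\sum_M(-1)^{|M|}\prod_{e\in M}u_e$.

Let $u$ have positive entries. Then $F(t,\sqrt u)$ is even in $t$ and nonzero at $t=0$, so $\lambda_{\max}(\sqrt u)>0$. Since $\lambda_{\max}$ is positively homogeneous, every ray in the open orthant leaves $S$ at a point where $\lambda_{\max}(\sqrt u)=1$. At this point $f(u)=0$. Hence $\partial S\cap V(f)$ has dimension $q^2-1$.

The polynomial $f$ is irreducible. Suppose $f=f_1f_2$ with nonconstant factors and $f_1(0)=f_2(0)=1$. The factors use disjoint sets of variables, because $f$ has degree one in each variable. Since $K_{q,q}$ is connected, there are adjacent edges $e,e'$ with $u_e$ in $f_1$ and $u_{e'}$ in $f_2$. Then $u_eu_{e'}$ has coefficient one in $f$, although $\{e,e'\}$ is not a matching.

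Theorem~\ref{thm:main}(ii) now gives $\bL(f)\le(q+r)^{O(1)}$. The part of $f$ of degree $q$ is $(-1)^q\per_q$, so (C2) completes the proof.
\end{proof}

\section{Conclusions and discussions}

We have bounded the complexity of $\partial S$ in two settings. When $S$ is defined by a fixed number of quantifier blocks, $\partial S$ lies on a limit of discriminants of small Lagrangians. When $S$ is defined by the homotopy type of a fiber, the same is true. In both cases the local branches of the boundary have cheap Taylor polynomials. By Theorem~\ref{thm:per}, the graph of the permanent is not such a boundary. This separates $\PH_\re$ from $\PAR_\re$ and shows that counting components is not $\FPAR_\re$-hard.

The method does not separate $\Po_\re$ from $\NP_\re$, or any two levels of $\PH_\re$, since the branches are cheap at every fixed level. For instance, the cone of nonnegative quartic forms in $n$ variables has a short description with one block. Its boundary lies on a discriminant of degree $n3^{n-1}$ \cite{Nie}. Is every nonzero multiple of this discriminant hard to compute? This is close to Conjecture~1.1 of \cite{Bur26}, and an answer must use more than one branch at a time. It would also be interesting to know whether Theorem~\ref{thm:main}(ii) holds with $L$ in place of $\bL$. For $k=0$ this is closely related to the factor conjecture discussed in \cite{Bur04}.

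\end{document}
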